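\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{{\textup d}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\Br}{{\mathfrak B}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Leb}{Leb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
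\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{One force, one statistics: quenched mixing for the 2D Navier--Stokes system with degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mixing theorems for randomly forced fluids describe averages over the force. We prove that the initial distribution is forgotten even when the force is frozen. Consider the 2D Navier--Stokes system on the torus with any viscosity, any analytic mean force, and a white noise acting on as few as four Fourier modes. If an ensemble of initial states has no atoms, and all its members are driven by the same realisation of the noise, then its statistics approach those of a measure determined by that realisation alone. Moreover, either any two solutions synchronise, or any two distinct solutions become conditionally independent samples of a non-atomic measure. When the top Lyapunov exponent is non-zero, its sign decides which case occurs. The proof shows that the motion of a pair of solutions is strong Feller and irreducible off the diagonal. It combines an effective form of H\"ormander's theorem with a description of the Lie algebra generated by the linearised Euler operators.

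\smallskip
\noindent
{\bf AMS subject classifications:} 35Q30, 35R60, 37A25, 37H15, 37L55, 60H07, 93B05

\smallskip
\noindent
{\bf Keywords:} Navier--Stokes system, quenched mixing, sample measure, two-point motion, synchronisation, H\"ormander condition, simultaneous controllability
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The statistical description of turbulence assumes that a fluid driven by a given force eventually forgets how it was prepared. Rigorous results establish an averaged form of this principle: the force is random, and the law of the solution, computed over all realisations of the force, converges to a unique stationary measure. This was proved in~\cite{FM95,KS00,EMS01,BKL02} for noises acting on all determining modes. Hairer and Mattingly~\cite{HM06,HM08} treated a white noise acting on a few modes, and Kuksin, Nersesyan and Shirikyan~\cite{KNS20} a bounded one.

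These theorems do not say what happens under one force. If an ensemble of initial states is driven by a single realisation of the noise, is the initial distribution forgotten? Averaged mixing does not imply this. For instance, Brownian rotations of a circle are exponentially mixing on average, while each realisation moves every ensemble rigidly. In this paper we give a positive answer for the Navier--Stokes system at every viscosity.

We write the system on $\T^2=\R^2/2\pi\Z^2$ in terms of the vorticity:
\begin{equation}\label{NS}
\dd\omega+(v\cdot\nabla\omega-\nu\Delta\omega-h)\,\dd t=\dd W,\qquad v=\nabla^\bot\Delta^{-1}\omega,\qquad W=\sum_{i=1}^d\varphi_i\beta_i .
\end{equation}
Here $\nu>0$, the $\beta_i$ are independent two-sided Brownian motions, and $h,\varphi_i$ are real-analytic functions of~$x$ with zero mean. We assume that the span of the~$\varphi_i$ contains
\begin{equation}\label{modes}
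\cos x_1,\quad \sin x_1,\quad \cos(x_1+x_2),\quad \sin(x_1+x_2).
\end{equation}
The phase space~$H$ consists of the functions in $L^2(\T^2)$ with zero mean. For a fixed realisation of~$W$, let $\Phi_{s,t}:H\to H$ be the solution map from time~$s$ to time~$t$, and let $\Phi_t=\Phi_{0,t}$. An ensemble is a probability measure~$\pi$ on~$H$, and its state at time~$t$ is the image measure~$\Phi_t\pi$.

Let $\mu$ be a stationary measure for~\eqref{NS}. By martingale convergence, $\Phi_{-t,0}\mu$ has a weak limit~$\mu_0$ as $t\to\infty$, which depends only on the past of the noise; see~\cite{LeJ87,Cra91} and~\cite[Section~4.2]{KS12}. The measures $\mu_t=\Phi_t\mu_0$ are called the \emph{sample measures}. We also set
$$
\mm=\E\,(\mu_0\otimes\mu_0),\qquad \chi=\lim_{t\to\infty}t^{-1}\log\|D\Phi_t(\omega)\|\in[-\infty,\infty).
$$
The second limit is taken for $\mu$-a.e.~$\omega$ and almost every~$W$. It is the top Lyapunov exponent.

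\begin{theorem}\label{MT}
For any $\nu>0$, the following assertions hold.
\begin{itemize}
\item[\bf(a)] For any probability measure~$\pi$ on~$H$ and any $f\in C_b(H)$,
\begin{equation}\label{variance}
\lim_{t\to\infty}\E\,\lag f,\Phi_t\pi-\mu_t\rag^2=\Bigl(\sum_{u\in H}\pi(\{u\})^2\Bigr)\,\E\bigl(\lag f^2,\mu_0\rag-\lag f,\mu_0\rag^2\bigr).
\end{equation}
If $\pi$ has no atoms, then this limit is zero and, for almost every~$W$,
\begin{equation}\label{cesaro}
\lim_{T\to\infty}\frac1T\int_0^T\lag f,\Phi_t\pi-\mu_t\rag^2\,\dd t=0 .
\end{equation}
\item[\bf(b)] Exactly one of the following alternatives takes place.
\begin{itemize}
\item[\bf(S)] The measure $\mu_0$ is almost surely a Dirac mass, and $\|\Phi_tu-\Phi_tu'\|\to0$ in probability for all $u,u'\in H$.
\item[\bf(C)] The measure $\mu_0$ almost surely has no atoms, $\mm$ has full support in $H\times H$, and for all $u\ne u'$ the law of $(\Phi_tu,\Phi_tu')$ converges to~$\mm$ in total variation.
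\end{itemize}
\item[\bf(c)] If $\chi>0$, then {\rm(C)} holds. If $\chi<0$, then {\rm(S)} holds, and for all $u,u'\in H$ the distance $\|\Phi_tu-\Phi_tu'\|$ almost surely decays exponentially.
\end{itemize}
\end{theorem}

Relation~\eqref{cesaro} concerns the deterministic Navier--Stokes system with a typical fixed force. Nothing is required of the ensemble except the absence of atoms: it may be carried by a short segment, or by a Cantor subset of one. By~\eqref{variance}, any~$n$ distinct initial states eventually estimate~$\lag f,\mu_t\rag$ with the same mean-square error as~$n$ independent samples of~$\mu_t$. No information on~$\chi$ is needed for these conclusions.

Assertion~(b) rules out intermediate behaviour, such as several coexisting random sinks, or a sink coexisting with a chaotic regime. By~(c), linear stability forces global synchronisation, whereas linear instability makes every perturbation of every initial state macroscopic.

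\smallskip
The averaged theory has recently been extended to noises localised in space~\cite{LXZ26}, to the primitive equations~\cite{LiLL26}, to Schr\"odinger equations~\cite{CXZ26} and to noises with memory~\cite{GK26}. Less is known for a frozen force. Synchronisation at large viscosity is due to Mattingly~\cite{Mat99}, and general criteria for synchronisation are given in~\cite{FGS17}. The support of~$\mu_0$ was identified with the minimal random attractor in~\cite{KS04}. Unique ergodicity for the direction of an infinitesimal perturbation was obtained recently in~\cite{LLL26,PSR26}. To our knowledge, neither convergence of ensembles nor ergodicity of pairs of solutions has been proved for~\eqref{NS} at arbitrary viscosity, even with a non-degenerate noise. Such convergence is a working assumption in climate dynamics~\cite{CSG11}.

In finite dimensions, the corresponding picture was developed by Le~Jan~\cite{LeJ87}, Baxendale and Stroock~\cite{BS88,Bax91}, and Ledrappier and Young~\cite{LY88}; see also~\cite{BY19}. The idea of deducing pathwise mixing from the two-point motion comes from that theory, in particular from~\cite{DKK04}. It was applied to fluid particles in~\cite{BBP22}.

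Two difficulties arise when the points are themselves solutions of a PDE. First, the noise cancels in the equation for the difference of two solutions, so that one has to control an infinite-dimensional bilinear system. Second, this control degenerates near the diagonal, where the pair may stay for very long times. The asymptotic couplings of~\cite{HM06,KNS20} must be maintained forever, and they are therefore sensitive to such excursions. We use instead continuity in total variation, which can be proved on a short time interval in a small ball.

\subsubsection*{What remains open}
We obtain no rate in~\eqref{variance}, and the almost sure convergence~\eqref{cesaro} is in the sense of time averages. We do not determine the alternative when $\chi=0$. One expects that $\chi>0$ for small~$\nu$. This is known for Galerkin truncations~\cite{BP24}, and we do not prove it for~\eqref{NS}. Our argument uses the Gaussian structure of the noise and does not cover the bounded forces of~\cite{KNS20}.

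\medskip
Section~\ref{s1} states an abstract version of assertions~(a) and~(b). It is proved in Section~\ref{s2}, using a finite-dimensional estimate established in Section~\ref{s3}. Section~\ref{s4} verifies its hypotheses for~\eqref{NS}, and Section~\ref{s5} proves~(c). Two technical lemmas are placed in the Appendix.

\subsubsection*{Notation and conventions}
For a Polish space~$X$, we denote by $\PP(X)$ the set of Borel probability measures and by $C_b(X)$ the space of bounded continuous functions. We write $\lag f,\mu\rag=\int f\,\dd\mu$. The total variation distance is $\|\cdot\|_{\rm var}$, and $\Lip f$ is the Lipschitz constant of~$f$. The bracket of vector fields is $[X,Y]=DY\,X-DX\,Y$. For linear operators, $[X,Y]=(\ad X)Y=XY-YX$. Inner products are extended bilinearly to complex vectors. Constants denoted by~$C$ may change from line to line.

\section{Quenched mixing for parabolic equations}\label{s1}

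\subsection{Setting of the problem}
Let $H$ be a separable real Hilbert space, and let $A\ge I$ be a self-adjoint operator in~$H$. We denote by~$\mathsf P_\lambda$ its spectral projection on $[1,\lambda]$ and assume that $\dim\mathsf P_\lambda H\le C\lambda^C$. For $r\ge0$, we set $|u|_r=\|\exp(rA^{1/2})u\|$. Consider the equation
\begin{equation}\label{SPDE}
\dd u=F(u)\,\dd t+\dd W,\qquad F(u)=-\nu Au+N(u),\qquad W=\sum_{i=1}^d\varphi_i\beta_i .
\end{equation}

\begin{description}
\item[(H$_1$) Regularity.] {\sl We have $N(u)=\sum_{j=0}^qN_j(u,\dots,u)$ with symmetric $j$-linear maps~$N_j$. There are $a\in[0,1)$ and $r_0>0$ such that
$$
|A^{-a}N_j(u_1,\dots,u_j)|_r\le C|u_1|_r\cdots|u_j|_r\quad\text{for }0\le r\le r_0 .
$$
The vectors $\varphi_i$ are not all zero, and $|A\varphi_i|_{r_0}<\infty$.}
\end{description}

Let $\HH$ be the span of the~$\varphi_i$. Let $E_t$ be the space of continuous paths $g:[0,t]\to\HH$ with $g(0)=0$, endowed with the supremum norm. We write $S_t(u,g)$ for the value at time~$t$ of the mild solution issued from~$u$, with~$W$ replaced by~$g$. Thus $\Phi_tu=S_t(u,W)$.

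\begin{description}
\item[(H$_2$) Existence.] {\sl The map $S_t$ is defined and continuous on $H\times E_t$ for every $t>0$, and~\eqref{SPDE} has a stationary measure~$\mu$.}
\end{description}

Let $\Br_n$ be the set of all Lie monomials of length at most~$n$ in the vector fields $F,\varphi_1,\dots,\varphi_d$, with the exception of~$F$ itself. These fields are defined at every~$u$ such that $|u|_r<\infty$ for some $r>0$; see Lemma~\ref{l-trees}.

\begin{definition}\label{d-H}
Equation~\eqref{SPDE} satisfies the \emph{effective H\"ormander condition} at $u_*\in H$ if there are $\alpha\in(0,1)$ and $\varrho\in(0,\frac12]$ with the following property. For any $r\in(0,r_0]$ and $R,\e>0$, and for all sufficiently large~$\lambda$, the inequality
\begin{equation}\label{horm}
\|\mathsf P_\lambda w\|\le e^{n}\max_{X\in\Br_n}|(X(u),w)|+\e\|w\|,\qquad n=\lfloor\lambda^\alpha\rfloor,
\end{equation}
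holds whenever $w\in H$, $\|u-u_*\|\le5\varrho$ and $|u|_r\le R$.
\end{definition}

A pair $z=(u,u')$ of solutions driven by the same noise solves an equation of the form~\eqref{SPDE} in $H\times H$, with $\hat F(z)=(F(u),F(u'))$ and $\hat\varphi_i=(\varphi_i,\varphi_i)$. We call it the \emph{pair equation}. It satisfies~(H$_1$). We write $P_t$ and $\hat P_t$ for the transition functions of the two equations, $\hat S_t$ for the solution map of the pair equation, and $\XX=\{(u,u'):u\ne u'\}$.

\begin{description}
\item[(H$_3$) Hypoellipticity of pairs.] {\sl The pair equation satisfies the effective H\"ormander condition at every point of~$\XX$.}
\item[(H$_4$) Controllability of pairs.] {\sl For any $z\in\XX$ and $t>0$, the set $\{\hat S_t(z,g):g\in E_t\}$ is dense in $H\times H$.}
\end{description}

Neither hypothesis asks for uniformity near the diagonal.

\subsection{Main result}

\begin{theorem}\label{t-main}
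Under Hypotheses {\rm(H$_1$)--(H$_4$)}, the stationary measure is unique, and assertions~{\rm(a)} and~{\rm(b)} of Theorem~\ref{MT} hold for~\eqref{SPDE}.
\end{theorem}

The analytic tool is the following local statement, which will be applied to the pair equation.

\begin{theorem}\label{t-TV}
Suppose that~\eqref{SPDE} satisfies~{\rm(H$_1$)}, has global solutions, and satisfies the effective H\"ormander condition at~$u_*$. Then, for any $t>0$,
$$
\|P_t(u,\cdot)-P_t(u_*,\cdot)\|_{\rm var}\to0\quad\text{as }u\to u_*.
$$
\end{theorem}

\section{Proof of the main result}\label{s2}

\subsection{General scheme}
We first deduce Theorem~\ref{t-main} from Theorem~\ref{t-TV}. The proof of the latter rests on the following observation. To divide a small perturbation by four in time~$t$, it suffices to control the modes with eigenvalues $\lambda\lesssim t^{-1}$. We show that this can be done by a shift of the noise of relative size $\exp(t^{-\alpha'})$, where $\alpha'<1$. If $t_k\sim k^{-b}$ with $1<b<1/\alpha'$, then both $\sum t_k$ and $\sum4^{-k}\exp(t_k^{-\alpha'})$ converge. The perturbation is therefore removed in finite time at a finite cost.

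This splitting of time is borrowed from Lebeau and Robbiano~\cite{LR95}. In each step we use the regularised control and the integration by parts of~\cite{HM06}. Related links between observability and Feller-type properties appear in~\cite{LX26a,LX26b}. The bound on the cost of one step comes from Theorem~\ref{t-eff}.

\subsection{Reduction to continuity in total variation}\label{s2.2}

\begin{proof}[Proof of Theorem~\ref{t-main}]
{\it Step 1: Preliminaries.} The law of~$W$ has full support in~$E_t$. By~(H$_4$), the measure $\hat P_t(z,\cdot)$ has full support for $z\in\XX$ and $t>0$. By~(H$_3$) and Theorem~\ref{t-TV}, it depends continuously on $z\in\XX$ in total variation. Taking marginals, we see that $P_t(u,\cdot)$ has both properties for all $u\in H$. In particular, $\mu$ has full support. If $\mu(\Gamma)=0$, then the continuous function $P_t(\cdot,\Gamma)$ vanishes $\mu$-a.e., and hence everywhere. Thus,
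\begin{equation}\label{ac}
P_t(u,\cdot)\ll\mu\quad\text{for }u\in H,\ t>0 .
\end{equation}

The measure $\mu$ has no atoms. Indeed, let $e$ be an eigenvector of~$A$ that is not orthogonal to~$\HH$. Then $(u(t),e)$ is a continuous semimartingale with quadratic variation~$ct$, where $c>0$. By the occupation time formula, it spends zero time at any given level. Stationarity now gives the claim.

By the definition of~$\mu_0$, we have the weak convergence
\begin{equation}\label{mumu}
(\mu\otimes\mu)\hat P_t=\E\,(\Phi_{-t,0}\mu\otimes\Phi_{-t,0}\mu)\to\mm .
\end{equation}
The Feller property implies that $\mm$ is stationary for the pair equation.

\smallskip
{\it Step 2: The case $\mm(\XX)=0$.} Here $\mu_0$ is almost surely a Dirac mass. Let $g_t(u,u')=\E\,(1\wedge\|\Phi_tu-\Phi_tu'\|)$. Since $g_t=\hat P_1g_{t-1}$, the family $\{g_t\}_{t\ge1}$ is equicontinuous at every point of~$\XX$. By~\eqref{mumu}, $\lag g_t,\mu\otimes\mu\rag\to0$. As $\mu\otimes\mu$ has full support, $g_t\to0$ pointwise. This proves~(S). Combining~(S) with~\eqref{mumu}, we also see that $\hat P_t(z,\cdot)\to\mm$ weakly for every $z\in H\times H$.

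\smallskip
{\it Step 3: The case $\mm(\XX)>0$.} The diagonal is invariant, so the restriction of~$\mm$ to it is stationary. Hence the normalised restriction~$\mm'$ of~$\mm$ to~$\XX$ is also stationary, and it has full support. As in~\eqref{ac}, we get $\hat P_t(z,\cdot)\ll\mm'$ for $z\in\XX$. Conversely, if $\hat P_t(z,\Gamma)=0$, then $\hat P_{t/2}(\cdot,\Gamma)$ vanishes on a dense subset of~$\XX$. It therefore vanishes on~$\XX$, and $\mm'(\Gamma)=0$.

Thus all transition probabilities from~$\XX$ are equivalent to the stationary measure~$\mm'$. By Doob's theorem~\cite{KSch15}, they converge to it in total variation. Since $\mu$ has no atoms, $(\mu\otimes\mu)(\XX)=1$, and~\eqref{mumu} gives $\mm=\mm'$. Hence $\mu_0\otimes\mu_0$ almost surely does not charge the diagonal. This proves~(C).

\smallskip
{\it Step 4: Proof of~\eqref{variance}.} In both cases, $\hat P_t(z,\cdot)\to\mm$ for $z\in\XX$. Taking marginals gives $P_t(u,\cdot)\to\mu$ for all~$u$, so $\mu$ is unique. Let $s=\sum_u\pi(\{u\})^2$. The diagonal has mass~$s$ for $\pi\otimes\pi$, and mass zero for $\pi\otimes\mu$ and $\mu\otimes\mu$. Therefore
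$$
\E\,\lag f,\Phi_t\pi-\Phi_t\mu\rag^2=\lag\hat P_t(f\otimes f),(\pi-\mu)^{\otimes2}\rag\to s\bigl(\lag f^2,\mu\rag-\lag f\otimes f,\mm\rag\bigr).
$$
The limit is the right-hand side of~\eqref{variance}. Finally, $(\Phi_t\mu,\mu_t)$ has the same law as $(\Phi_{-t,0}\mu,\mu_0)$, so that $\E\,\lag f,\Phi_t\mu-\mu_t\rag^2\to0$.

\smallskip
{\it Step 5: Proof of~\eqref{cesaro}.} Let $z_t=\hat S_t(z,W)$ and $g\in C_b(H\times H)$. We claim that
\begin{equation}\label{LLN}
\frac1T\int_0^Tg(z_t)\,\dd t\to\lag g,\mm\rag\quad\text{almost surely},
\end{equation}
for every $z\in\XX$ in case~(C), and for every~$z$ in case~(S).

In case~(C), this follows from Birkhoff's theorem and the relation $\hat P_1(z,\cdot)\ll\mm$. In case~(S), Birkhoff's theorem and~\eqref{ac} show that the marginals of the empirical measures of~$z_t$ converge to~$\mu$. These empirical measures are thus almost surely tight. By the law of large numbers for bounded martingale differences, the time average of $(g-\hat P_sg)(z_t)$ tends to zero almost surely, for each~$g$ and~$s$. Using countably many~$g$ and~$s$, we conclude that all limit points are stationary. By Step~2, they coincide with~$\mm$.

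Now condition on the past of the noise, which fixes~$\mu_0$, and write
$$
\lag f,\Phi_t\pi-\mu_t\rag^2=\int(f\otimes f)(z_t)\,(\pi-\mu_0)^{\otimes2}(\dd z).
$$
The signed measure on the right has total mass zero, and in case~(C) it is concentrated on~$\XX$. Hence~\eqref{cesaro} follows from~\eqref{LLN}, Fubini's theorem and dominated convergence.
\end{proof}

\subsection{Reduction to a one-step estimate}
In the rest of this section, we assume the hypotheses of Theorem~\ref{t-TV}. Let $\kappa:\HH\to\HH$ be a smooth compactly supported map that is the identity on the unit ball and satisfies $\|\kappa\|<2$. We set
\begin{gather*}
\widetilde S_t(u,g)=S_t(u,\kappa\circ g),\qquad \widetilde P_tf(u)=\E f(\widetilde S_t(u,W)),\\
\BB=\BB(r,R)=\{u:\|u-u_*\|\le3\varrho,\ |u|_r\le R\}.
\end{gather*}

\begin{proposition}\label{p-step}
For any $r\in(0,r_0]$, $R>0$ and $\alpha'\in(\alpha,1)$ there is $t_*>0$ such that, for $t\le t_*$ and any bounded Lipschitz function $f:H\to\R$,
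\begin{equation}\label{step}
\Lip\bigl(\widetilde P_tf|_\BB\bigr)\le\exp(t^{-\alpha'})\|f\|_\infty+\tfrac14\Lip f .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t-TV}]
Let $\tau>0$ be small. By Lemma~\ref{l-local}(a), there is~$R$ such that $S_s(u,g)\in\BB:=\BB(r_0\tau,R)$ whenever $\tau\le s\le2\tau$, $\|u-u_*\|\le\varrho$ and $\|g\|_{E_s}\le\varrho$. Fix $\alpha'\in(\alpha,1)$ and $b\in(1,1/\alpha')$. Let $t_k=\sigma k^{-b}$, where $\sigma\le t_*$ is so small that $\sum_kt_k\le\tau$. For $0\le k\le\infty$, define
$$
T_k=\tau+\sum_{1\le j\le k}t_j,\qquad \Omega_k=\Bigl\{\sup_{s\le T_k}\|W(s)\|\le\varrho\Bigr\}.
$$

Take a Lipschitz function~$f$ with $|f|\le1$ and an integer~$n$. Set $f_n=f$. Given~$f_k$, let $f_{k-1}:H\to[-1,1]$ be an extension of $\widetilde P_{t_k}f_k|_\BB$ with the same Lipschitz constant. By~\eqref{step},
$$
\Lip f_0\le C_\tau+4^{-n}\Lip f,\qquad C_\tau=\sum_{k\ge1}4^{1-k}\exp(t_k^{-\alpha'})<\infty .
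$$

Let $u(s)$ be the solution issued from~$u$, where $\|u-u_*\|\le\varrho$. On~$\Omega_{k-1}$ we have $u(T_{k-1})\in\BB$. On~$\Omega_k$ the cut-off does not affect the increments of~$W$ on $[T_{k-1},T_k]$. Independence of the increments gives
$$
\bigl|\E\,\I_{\Omega_k}f_k(u(T_k))-\E\,\I_{\Omega_{k-1}}f_{k-1}(u(T_{k-1}))\bigr|\le\IP(\Omega_{k-1}\setminus\Omega_k).
$$
Summing over~$k$, we obtain $|P_{T_n}f(u)-\E\,\I_{\Omega_0}f_0(u(\tau))|\le2\,\IP(\Omega_\infty^c)$. On~$\Omega_0$, the map $u\mapsto u(\tau)$ is Lipschitz by Lemma~\ref{l-local}(b). Comparing~$u$ with~$u_*$ and letting $n\to\infty$, we get
$$
|P_{T_\infty}f(u)-P_{T_\infty}f(u_*)|\le4\,\IP(\Omega_\infty^c)+C\,C_\tau\|u-u_*\| .
$$
The right-hand side does not depend on~$f$, so it bounds the total variation distance at time~$T_\infty\le2\tau$, and hence at all later times. Let first $u\to u_*$ and then $\tau\to0$.
\end{proof}

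\subsection{Reduction to an observability inequality}
Let $J=D_u\widetilde S_t(u,W)$. Define $\cA:L^2([0,t],\R^d)\to H$ by letting $\cA v$ be the derivative of $\widetilde S_t(u,\cdot)$ at~$W$ in the direction of the path $\sum_i\varphi_i\int_0^\cdot v_i\,\dd s$. Let $\MM=\cA\cA^*$.

\begin{proposition}\label{p-obs}
Let $\alpha''\in(\alpha,1)$ and $K=\exp(t^{-\alpha''})$. With probability tending to~$1$ as $t\to0$, uniformly in $u\in\BB$, we have
\begin{equation}\label{obs}
\|J^*w\|\le K(\MM w,w)^{1/2}+\tfrac1{10}\|w\|\quad\text{for all }w\in H .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p-step}]
By finite-dimensional projection and mollification, we may assume that $f\in C^1$. Since $\BB$ is convex, it suffices to bound $D\widetilde P_tf(u)\xi$ for $u\in\BB$ and $\|\xi\|=1$. Fix $\alpha''\in(\alpha,\alpha')$ and set
$$
\gamma=(10K)^{-2},\qquad U=\gamma(\MM+\gamma)^{-1},\qquad v=\cA^*(\MM+\gamma)^{-1}J\xi .
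$$
Then $J\xi=\cA v+UJ\xi$. Denoting by~$\delta$ the Skorokhod integral and integrating by parts, we find
\begin{equation}\label{ibp}
D\widetilde P_tf(u)\xi=\E\bigl(f(\widetilde S_t)\,\delta(v)\bigr)+\E\bigl(Df(\widetilde S_t)\,UJ\xi\bigr).
\end{equation}

By Lemma~\ref{l-local}(b), $v$ is a $C^1$ function of $W\in E_t$, and both~$v$ and its Fr\'echet derivative are bounded by $C\gamma^{-2}$. If $B$ is a bounded operator from~$E_t$ to a Hilbert space, then its restriction to the Cameron--Martin space has squared Hilbert--Schmidt norm $\E\|BW\|^2\le C\|B\|^2$. The standard $L^2$ bound for~$\delta$ (see~\cite[Proposition~1.3.1]{Nua06}) thus gives $\E|\delta(v)|\le C\gamma^{-2}\le\exp(t^{-\alpha'})$ for small~$t$.

Next, $\|U\|\le1$ and $\|U\MM U\|\le\gamma$. Applying~\eqref{obs} to vectors in the range of~$U$, we get $\|UJ\|=\|J^*U\|\le\frac15$ on the event where~\eqref{obs} holds. Since always $\|UJ\|\le C$, we have $\E\|UJ\|\le\frac14$ for small~$t$. Substituting these bounds into~\eqref{ibp} gives~\eqref{step}.
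\end{proof}

\subsection{Proof of Proposition~\ref{p-obs}}
We work on the event $\{\|W\|_{E_t}<\varrho\}$, whose probability tends to~$1$. On this event the cut-off is inactive. For small~$t$, Lemma~\ref{l-local} gives $\|u(s)-u_*\|\le5\varrho$ and $|u(s)|_r\le C$ for $s\le t$. If $J_{s,t}$ is the propagator of the linearised equation, then
$$
(\MM w,w)=\sum_i\int_0^t(J_{s,t}\varphi_i,w)^2\,\dd s .
$$
Let $\|w\|=1$ and $\lambda=4/(\nu t)$. By Lemma~\ref{l-local}(c),
\begin{equation}\label{high}
\|J^*w\|\le\|\mathsf P_\lambda w\|+e^{-4}+Ct^{1-a}.
\end{equation}

{\it Step 1: Galerkin approximation.} Let $\mathsf P=\mathsf P_{\lambda^2}$, $M=\lfloor\lambda^\alpha\rfloor$, $\Lambda=\lceil\lambda^{C_0}\rceil$ and $T=\Lambda^{-18}$. On $[t-T,t]$, consider the equation
$$
\dd x=\mathsf PF(x)\,\dd s+\mathsf P\,\dd W,\qquad x(t-T)=\mathsf Pu(t-T).
$$
The dimension of~$\mathsf PH$, and the supremum of~$\mathsf PF$ on a complex ball of fixed radius, are polynomially bounded in~$\lambda$. Hence, for a large fixed~$C_0$, Theorem~\ref{t-eff} applies to this equation conditionally on the noise up to time $t-T$.

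Let $J^{\mathsf P}_{s,t}$ be the linearised Galerkin propagator. For $X\in\Br_M$, let $X^{\mathsf P}$ be the same monomial formed from $\mathsf PF$ and~$\mathsf P\varphi_i$. By Lemma~\ref{l-local}, the vectors $x(s)$, $J_{s,s'}\varphi_i$ and $J^{\mathsf P}_{s,s'}\mathsf P\varphi_i$ are bounded in the norm~$|\cdot|_r$. Also, $|(I-\mathsf P)y|_{r/2}\le e^{-r\lambda/2}|y|_r$. Subtracting the Duhamel formulas, we get
\begin{equation}\label{gal}
|x(s)-u(s)|_{r/2}+\|J^{\mathsf P}_{s,t}\mathsf P\varphi_i-J_{s,t}\varphi_i\|\le Ce^{-r\lambda/2}.
\end{equation}
Since $\alpha<1$, Lemma~\ref{l-trees} gives, for large~$\lambda$,
\begin{equation}\label{galX}
\|X^{\mathsf P}(x(s))-X(u(s))\|\le(CM)^{CM}e^{-r\lambda/2}\le e^{-r\lambda/4},\qquad X\in\Br_M .
\end{equation}

{\it Step 2: Application of Theorem~\ref{t-eff}.} The function $p(s)=(J^{\mathsf P}_{s,t})^*\mathsf Pw$ solves the adjoint Galerkin equation, and $\|p(s)-\mathsf Pw\|\le C\Lambda T$. Outside an event of probability at most~$\Lambda^{-1}$, which does not depend on~$w$, it satisfies one of the two alternatives of Theorem~\ref{t-eff}.

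In case~(i), inequality~\eqref{gal} gives
$$
(\MM w,w)^{1/2}\ge\Lambda^{-300M}-Ce^{-r\lambda/2}\ge\exp(-C\lambda^\alpha\log\lambda).
$$
Since $\|J\|\le C$ and $\alpha''>\alpha$, inequality~\eqref{obs} follows for small~$t$.

In case~(ii), we apply~\eqref{horm} with $\e=\frac1{40}$ to the point~$u(s)$ and the vector~$p(s)$. In view of~\eqref{galX},
$$
\|\mathsf P_\lambda p(s)\|\le e^M\bigl(\Lambda^{-M}+2e^{-r\lambda/4}\bigr)+\tfrac1{40}\|p(s)\|.
$$
Thus $\|\mathsf P_\lambda w\|\le\frac1{20}$ for small~$t$, and~\eqref{obs} follows from~\eqref{high}. \qed

\section{An effective H\"ormander theorem}\label{s3}

We need a lower bound for the Malliavin matrix whose exponent is \emph{linear} in the length of the brackets. Iterating Norris's lemma would give an exponent growing exponentially. We use instead a single stochastic Taylor expansion, as Kusuoka and Stroock~\cite{KSt85} did, together with the Carbery--Wright inequality. For earlier uses of that inequality on Wiener space, see~\cite{NNP13}.

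In~$\R^D$, consider the equations
\begin{equation}\label{fd}
\dd x=f(x)\,\dd s+\dd W,\quad x(0)=x_0,\qquad \dot p=-Df(x)^*p,
\end{equation}
where $f$ is a polynomial vector field and $W=\sum_{i=1}^d\varphi_i\beta_i$. In this section, $\Br_M$ is formed from $f,\varphi_1,\dots,\varphi_d$.

\begin{theorem}\label{t-eff}
There is an absolute constant~$\Lambda_0$ with the following property. Let $\Lambda\ge\Lambda_0$ and $1\le M\le\Lambda^{1/2}$ be integers, and let $T=\Lambda^{-18}$. Suppose that $D\le\Lambda$, $d<\Lambda$, $\sum_i|\varphi_i|^2\le\Lambda$, and $|f|\le\Lambda$ on the complex ball $|x-x_0|\le4$. Then, on an event of probability at least $1-\Lambda^{-1}$, every solution~$p$ with $|p(0)|\le2$ has at least one of the following properties:
\begin{itemize}
\item[\rm(i)] $\sum_i\int_0^T(\varphi_i,p(s))^2\,\dd s\ge\Lambda^{-600M}$;
\item[\rm(ii)] there is $s\in[0,T]$ such that $|(X(x(s)),p(s))|\le\Lambda^{-M}$ for all $X\in\Br_M$.
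\end{itemize}
\end{theorem}

\begin{proof}
Throughout the proof, $\Lambda$ is large. As long as $s\le T$ and $|W|\le\frac12$, we have $|x-x_0|\le1$, $|Df(x)|\le\Lambda$ and $|p(s)|\le\frac32|p(0)|$. The probability that $|W|$ exceeds~$\frac12$ before time~$T$ is at most $4\Lambda T$.

\smallskip
{\it Step 1: Brackets as Taylor coefficients.} Let $z=(x,p)$. Let $V$ be the derivation along the drift $(f,-Df^*p)$, and let
$$
\LL_i=\varphi_i\cdot\nabla_x\quad(1\le i\le d),\qquad \LL_0=V+\tfrac12\sum_{i=1}^d\LL_i^2 .
$$
For a word $I=(i_1,\dots,i_k)$ in the letters $0,\dots,d$, we write $\LL_I=\LL_{i_1}\cdots\LL_{i_k}$ and $|I|=k$. For a vector field~$Y$, let $g_Y(z)=(Y(x),p)$. Then $Vg_Y=g_{[f,Y]}$ and $\LL_ig_Y=g_{[\varphi_i,Y]}$ for $i\ge1$.

By the Jacobi identity, any $X\in\Br_M$ is a signed sum of at most~$2^M$ nested brackets $[Y_k,[\dots,[Y_1,\varphi_i]]]$, where $k<M$ and each~$Y_j$ is a generator. Substituting $V=\LL_0-\frac12\sum_i\LL_i^2$, we obtain
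\begin{equation}\label{words}
g_X=\sum_i\sum_{|I|\le2M}a_{i,I}\,\LL_Ig_{\varphi_i},\qquad \sum_{i,I}|a_{i,I}|\le(2\Lambda)^M .
\end{equation}

Let $\mathcal Z=\{|x-x_0|\le2,\ |p|\le4\}$. On the complex $1$-neighbourhood of~$\mathcal Z$, the drift is bounded by~$6\Lambda$, and $|g_{\varphi_i}|\le\Lambda$. By Cauchy's estimate, applying one operator~$\LL_j$ and shrinking the neighbourhood by~$\Lambda^{-1}$ multiplies a supremum by at most~$\Lambda^4$. Hence
\begin{equation}\label{cauchy}
\sup_{\mathcal Z}|\LL_Ig_{\varphi_i}|\le\Lambda^{4|I|+1}\quad\text{for }|I|\le\Lambda .
\end{equation}
In particular, $|X(x)|\le\Lambda^{11M}$ for $X\in\Br_M$ and $|x-x_0|\le2$.

\smallskip
{\it Step 2: One short interval.} Let $\tau=\Lambda^{-20}$. Suppose that~\eqref{fd} starts from a deterministic point $z_1=(x_1,p_1)$ such that $|x_1-x_0|\le1$, $|p_1|\le3$, and $|g_X(z_1)|\ge\frac12\Lambda^{-M}$ for some $X\in\Br_M$. We claim that
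\begin{equation}\label{window}
\IP\Bigl\{\sum_i\int_0^\tau(\varphi_i,p)^2\,\dd s\ge\Lambda^{-575M}\Bigr\}\ge\tfrac12 .
\end{equation}

By~\eqref{words}, there are a function $g=g_{\varphi_i}$ and a word~$I_*$ with $|I_*|\le2M$ such that the numbers $c_I=\LL_Ig(z_1)$ satisfy $|c_{I_*}|\ge\Lambda^{-3M}$. Let $n=115M$ and $\beta_0(s)=s$. Iterating It\^o's formula gives $g(z(s))=Y(s)+R(s)$, where
$$
Y(s)=\sum_{|I|\le n}c_I\int_{0<t_1<\dots<t_k<s}\dd\beta_{i_1}(t_1)\cdots\dd\beta_{i_k}(t_k).
$$
The remainder~$R$ is the sum of the analogous integrals with $|I|=n+1$ and with integrands $\LL_Ig(z(t_1))$. In~$R$, we stop~$z$ when $|W|$ reaches~$\frac12$. The stopped process stays in~$\mathcal Z$, and the expansion remains valid on $[0,\tau]$ outside an event of probability at most $4\Lambda\tau$. By~\eqref{cauchy},
\begin{equation}\label{rem}
(\E R(s)^2)^{1/2}\le\Lambda^{n+1}\Lambda^{4(n+1)+1}\tau^{(n+1)/2}\le\Lambda^{-5n},\qquad s\le\tau .
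\end{equation}

We next bound the mean of $Q=\int_0^\tau Y^2\,\dd s$ from below. Let $j_1,\dots,j_k$ be the non-zero letters of~$I_*$, in order. A word with these non-zero letters is determined by the lengths $m=(m_0,\dots,m_k)$ of the blocks of zeros around them; denote it by~$I(m)$. The contribution of these words to~$Y(s)$ is the iterated Wiener integral with respect to $\beta_{j_1},\dots,\beta_{j_k}$ of the polynomial
$$
\Theta(s_0,\dots,s_k)=\sum_{|m|\le n-k}c_{I(m)}\prod_{l=0}^k\frac{s_l^{m_l}}{m_l!}.
$$
Here $s_0,\dots,s_k$ are the gaps between the points $0,t_1,\dots,t_k,s$. Iterated Wiener integrals with different sequences of letters are orthogonal. Therefore
$$
\E Q\ge\int_{[0,\ell]^{k+1}}\Theta^2,\qquad \ell=\frac{\tau}{k+1}\ge\Lambda^{-21}.
$$

The normalised Legendre polynomial of degree~$j$ on $[0,1]$ has coefficients bounded by~$16^j$, and there are at most $2^{n+1}$ multi-indices with $|m|\le n-k$. Expanding in products of Legendre polynomials, we see that each coefficient of a polynomial of degree at most $n-k$ is bounded by~$32^n$ times its norm in $L^2([0,1]^{k+1})$. Apply this to $\Theta(\ell\,\cdot)$ and to the multi-index~$m$ of~$I_*$. Since $k+1+2|m|\le5M$ and $m!\le\Lambda^{2M}$, we obtain
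$$
\E Q\ge32^{-2n}\,\ell^{\,k+1+2|m|}\,\frac{c_{I_*}^2}{(m!)^2}\ge\Lambda^{-n}\Lambda^{-105M-6M-4M}=\Lambda^{-2n}.
$$

The Carbery--Wright inequality~\cite[Theorem~8]{CW01} states that a non-zero polynomial~$Q$ of degree at most~$j$ in independent Gaussian variables satisfies $\IP\{|Q|<\e\,\E|Q|\}\le Cj\e^{1/j}$, where $C$ is an absolute constant. It extends to $L^2$ limits of such polynomials, and our~$Q$ is such a limit with $j=2n$. Hence
$$
\IP\{Q<\Lambda^{-4n}\}\le2Cn/\Lambda\le C'\Lambda^{-1/2}.
$$
By~\eqref{rem}, $\IP\{\int_0^\tau R^2\,\dd s>\Lambda^{-6n}\}\le\Lambda^{-4n}$. Outside the three exceptional events, $\int_0^\tau g(z)^2\,\dd s\ge\Lambda^{-5n}$. This proves~\eqref{window}.

\smallskip
{\it Step 3: Uniformity in~$p$.} Divide $[0,T]$ into $\Lambda^2$ intervals of length~$\tau$. Fix $p(0)$ with $|p(0)|\le2$. By~\eqref{window} and the Markov property, the event
\begin{equation}\label{bad}
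\sup_{s\le T}|W|\le\tfrac12,\quad \inf_{s\le T}\max_{X\in\Br_M}|g_X(z(s))|\ge\tfrac12\Lambda^{-M},\quad \sum_i\int_0^T(\varphi_i,p)^2\,\dd s<\Lambda^{-575M}
\end{equation}
has probability at most $2^{-\Lambda^2}$.

Choose a $\Lambda^{-300M}$-net in the ball $|p(0)|\le2$ with at most $(5\Lambda^{300M})^\Lambda$ points. Suppose that $\sup|W|\le\frac12$ and that some solution violates both~(i) and~(ii). Since $p$ is linear in~$p(0)$ and $|X|\le\Lambda^{11M}$, the solution issued from the nearest point of the net satisfies~\eqref{bad}. The exceptional probability is therefore at most
$$
4\Lambda^{-17}+(5\Lambda^{300M})^\Lambda\,2^{-\Lambda^2}\le\Lambda^{-1},
$$
where we used that $M\le\Lambda^{1/2}$.
\end{proof}

\section{Application to the Navier--Stokes system}\label{s4}

We verify (H$_1$)--(H$_4$) for~\eqref{NS}. This will prove assertions~(a) and~(b) of Theorem~\ref{MT}. Let $A=-\Delta$ and
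$$
B(\omega,\omega')=\nabla^\bot\Delta^{-1}\omega\cdot\nabla\omega',\qquad Q(\omega,\omega')=B(\omega,\omega')+B(\omega',\omega).
$$
The product of an $H^1$ function and an $L^2$ function belongs to $L^{4/3}\subset H^{-1/2}$. Writing~$B$ in divergence form, we see that it is bounded from $L^2\times L^2$ to~$H^{-3/2}$. Applying the same product estimate to the moduli of the Fourier coefficients, and using $e^{r|j+k|}\le e^{r|j|}e^{r|k|}$, we obtain~(H$_1$) with $a=\frac34$. Hypothesis~(H$_2$) is classical, and $\int\|\nabla\omega\|^2\mu(\dd\omega)<\infty$; see~\cite[Chapter~2]{KS12}.

\subsection{The Lie algebra of the linearised Euler operators}
All indices in this section belong to $\Z^2\setminus\{0\}$. Let $e_k=e^{ik\cdot x}$ and $j\wedge k=j_1k_2-j_2k_1$. We set $T_\xi=Q(\xi,\cdot)$ and $T_j=T_{e_j}$. Then
\begin{equation}\label{c}
T_je_k=c(j,k)\,e_{j+k},\qquad c(j,k)=(j\wedge k)\bigl(|j|^{-2}-|k|^{-2}\bigr).
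\end{equation}
As in the work of Bedrossian and Punshon-Smith~\cite{BP24} on Galerkin truncations, we separate the entries of these operators with the help of the diagonal commutators $D_j=[T_j,T_{-j}]$. We have $D_je_k=d_j(k)e_k$, where $d_j(k)=0$ for $k\parallel j$, and otherwise
\begin{equation}\label{d}
d_j(k)=(j\wedge k)^2\bigl(|j|^{-2}-|k|^{-2}\bigr)\bigl(|k-j|^{-2}-|k+j|^{-2}\bigr).
\end{equation}
The symbol $d_j(k)$ is real, is odd in~$k$, and tends to zero as $|k|\to\infty$. Let~$\mathfrak d$ be the real span of the~$D_j$.

\begin{lemma}\label{l-diag}
Every real odd function on a finite symmetric set of indices is the restriction of the symbol of an operator in~$\mathfrak d$.
\end{lemma}

\begin{proof}
Let $I$ be a finite set containing no opposite vectors. By duality, it suffices to show that if $\sum_{k\in I}a_kd_j(k)=0$ for all~$j$, then all~$a_k$ vanish. With $|j|^2=j_1^2+j_2^2$, formula~\eqref{d} defines a rational function of $j\in\C^2$. The relation holds at all lattice points outside finitely many lines, so it is an identity between rational functions.

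Fix $k\in I$ and consider the line $j=k+s(1,i)$, $s\in\C$. On this line $|j-k|^2$ vanishes, whereas $|j-p|^2$ is non-constant for every real $p\ne k$. Multiplying the identity by $|j-k|^2$ and restricting it to the line, we get $a_k(j\wedge k)^2(|j|^{-2}-|k|^{-2})=0$. Both $j\wedge k$ and $|j|^2$ are non-constant on the line, so $a_k=0$.
\end{proof}

Let $E_{k,l}$ be the matrix unit taking~$e_l$ to~$e_k$. For non-parallel $k,l$, define
$$
X_{k,l}=\bigl(|k-l|^{-2}-|l|^{-2}\bigr)E_{k,l}-\bigl(|k-l|^{-2}-|k|^{-2}\bigr)E_{-l,-k}.
$$
By~\eqref{c}, $(k\wedge l)X_{k,l}$ consists of the two entries of~$T_{k-l}$ that connect $\{\pm k\}$ with~$\{\pm l\}$.

\begin{lemma}\label{l-sl}
The complex Lie algebra generated by the~$X_{k,l}$ contains every traceless matrix with finitely many non-zero entries.
\end{lemma}

\begin{proof}
Write $l\to k$ if $k\nparallel l$ and $|k-l|\ne|l|$. If $k,l,m$ are pairwise non-parallel, then $[X_{m,k},E_{k,l}]$ is a multiple of~$E_{m,l}$, non-zero when $k\to m$. Likewise, $[E_{k,l},X_{l,m}]$ is a multiple of~$E_{k,m}$, non-zero when $m\to l$.

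For $k_0=(1,0)$ and $l_0=(1,1)$ we have $X_{k_0,l_0}=\frac12E_{k_0,l_0}$. Given $k\nparallel l$, choose $m,m'$ that are parallel neither to each other nor to any of $k_0,l_0,k,l$, and satisfy
$$
k_0\to m\to k,\qquad l\to m'\to l_0 .
$$
This is possible because only finitely many lines and circles are excluded. We obtain successively $E_{m,l_0}$, $E_{m,m'}$, $E_{k,m'}$ and~$E_{k,l}$. The commutators of these matrices give~$E_{k,l}$ for distinct parallel $k,l$, and then all differences $E_{k,k}-E_{l,l}$.
\end{proof}

\subsection{Hypoellipticity of pairs}
For a function~$\xi$, let $\hat\xi=(\xi,\xi)$. For a linear operator~$T$, let $\hat T$ be the vector field $(\omega,\omega')\mapsto(T\omega,T\omega')$. Brackets of such fields correspond, up to sign, to commutators of the operators. We say that a complex vector field on $H\times H$ has \emph{cost} at most~$n$ if it is a linear combination of elements of~$\Br_n$, formed for the pair equation, with coefficients whose moduli have sum at most~$e^n$. The cost of a bracket is at most the sum of the costs.

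\smallskip
{\it Step 1: The fields $\hat e_j$ and~$\hat T_j$.} We have
\begin{equation}\label{first}
[\hat e_j,\hat F]=-\nu|j|^2\hat e_j-\hat T_j,\qquad [\hat e_k,[\hat e_j,\hat F]]=-c(j,k)\,\hat e_{j+k}.
\end{equation}
By~\eqref{modes}, the fields~$\hat e_j$ with $j=\pm(1,0),\pm(1,1)$ have finite cost. By~\eqref{first}, so do those with $j=\pm(0,1)$. If $|l|=1<|k|$ and $l\nparallel k$, then $|c(l,k)|\ge\frac12$. Any~$j$ with $|j|>1$ can be reached from $\pm(1,1)$ by $O(|j|)$ steps $k\mapsto k+l$ of this kind. Hence $\hat e_j$ and~$\hat T_j$ have cost at most~$C|j|$.

\smallskip
{\it Step 2: Finite matrices.} Let $\mathfrak a$ be the set of operators~$X$ of finite order in the Sobolev scale that have the following property. There are~$C$ and operators $X_n$, $n\ge1$, such that $\hat X_n$ has cost at most~$Cn$ and
$$
\|(X-X_n)\omega\|_{H^s}\le C_se^{-n}\|\omega\|_{H^{s+C}}\quad\text{for all }s\ge0 .
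$$
Taking sums and commutators of the approximants shows that $\mathfrak a$ is a complex Lie algebra. We claim that it contains~$X_{k,l}$.

Let $j=k-l$. If $D\in\mathfrak d$ has symbol~$d$, then $\ad D$ multiplies the entry $(p+j,p)$ of~$T_j$ by $\theta_D(p)=d(p+j)-d(p)$. By Lemma~\ref{l-diag}, we can choose~$D$ with $\theta_D(l)=\theta_D(-k)=1$. The set $I=\{p:|\theta_D(p)|>e^{-1}\}$ is finite. Choose $D'\in\mathfrak d$ whose symbol equals~$1$ at $k$ and~$-l$, equals~$-1$ at $l$ and~$-k$, and vanishes at the other points of $I\cup(I+j)$. On~$I$, the function~$\theta_{D'}$ takes values in $\{0,\pm1,\pm2\}$, and it equals~$2$ exactly at~$l$ and~$-k$. Let $\Theta$ be a polynomial that vanishes at $0,\pm1,-2$ and satisfies $\Theta(2)=1$. Then
$$
(\ad D)^n\,\Theta(\ad D')\,T_j-(k\wedge l)X_{k,l}
$$
has non-zero entries only in the positions $(p+j,p)$, and these are bounded by $Ce^{-n}|p|$. This proves the claim. By Lemma~\ref{l-sl}, $\mathfrak a$ contains all finite traceless matrices.

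\smallskip
{\it Step 3: Proof of~\eqref{horm}.} Let $z_*\in\XX$. There are an index~$l$ and numbers $c_0,\varrho>0$ such that the Fourier coefficients of $z=(\omega,\omega')$ satisfy $|\omega_l-\omega'_l|\ge c_0$ whenever $\|z-z_*\|\le5\varrho$. Fix distinct indices $m_1,m_2,m'$, different from~$l$, with $m_1\nparallel m_2$. For any sufficiently large~$k$, choose $m\in\{m_1,m_2\}$ not parallel to~$k$. Then
\begin{equation}\label{Ekl}
\bigl[[T_{k-m},E_{m,m'}],E_{m',l}\bigr]=c(k-m,m)\,E_{k,l},
\end{equation}
and $|c(k-m,m)|$ is bounded away from zero.

Let $n=\lceil\lambda^{1/2}\rceil$. In~\eqref{Ekl}, replace the fixed matrices $E_{m,m'}$ and~$E_{m',l}$ by their $n$-th approximants. For the finitely many remaining~$k$, use Step~2 directly. Since $T_{k-m}:H^{s+1}\to H^s$ has norm polynomially bounded in~$|k|$, we conclude the following. For $|k|\le n$ and $k\ne l$, there is a field of cost at most~$Cn$ that differs from~$\hat E_{k,l}$ by at most $Cn^Ce^{-n}$ on the set $\{|z|_r\le R\}$.

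Let $w=(w_1,w_2)$, and let $\Sigma$ stand for any quantity bounded by
$$
e^{Cn}\max_{X\in\Br_{Cn}}|(X(z),w)|+Cn^Ce^{-n}\|w\| .
$$
Pairing~$w$ with $\hat e_k$ and~$\hat E_{k,l}(z)$, we get
$$
|(e_k,w_1)+(e_k,w_2)|\le\Sigma,\qquad |\omega_l(e_k,w_1)+\omega'_l(e_k,w_2)|\le\Sigma .
$$
Since $|\omega_l-\omega_l'|\ge c_0$, it follows that $|(e_k,w_1)|+|(e_k,w_2)|\le\Sigma$. For $k=l$, use $E_{l,l}-E_{m',m'}$ in place of~$E_{k,l}$; the terms containing~$e_{m'}$ have already been estimated. Summing over $|k|\le n$ gives~\eqref{horm} with any $\alpha\in(\frac12,1)$. This proves~(H$_3$).

\subsection{Controllability of pairs}
We use the saturation method of Agrachev and Sarychev~\cite{AS06}, in the scaling form of~\cite{GHM18}. Write $z\rightsquigarrow z'$ if for any $\e>0$ there are $t\le\e$ and $g\in E_t$ with $\|\hat S_t(z,g)-z'\|<\e$. This relation is transitive, and it is closed in~$z'$.

Suppose that a smooth function~$\bar\omega$ solves the controlled equation on $[0,\delta]$ up to an error~$\zeta$, and that $\omega$ is the exact solution with the same initial state. The energy estimate for their difference gives
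\begin{equation}\label{stab}
\|\omega(\delta)-\bar\omega(\delta)\|\le\exp\Bigl(\int_0^\delta\|\nabla\bar\omega\|_\infty\dd t\Bigr)\int_0^\delta\|\zeta\|\,\dd t .
\end{equation}
We apply this inequality to both components of a smooth pair and let $\delta\to0$.

\smallskip
{\it Step 1: Common translations.} Call a smooth real function~$\xi$ \emph{admissible} if $z\rightsquigarrow z+s\hat\xi$ for all smooth~$z$ and all $s\in\R$. Admissible functions form a vector space. It contains~$\HH$: take $g(t)=t\xi/\delta$ and $\bar\omega=\omega+g$.

If $\xi$ is admissible, translate by $\delta^{-1/2}\xi$, wait for time~$\delta$ with zero control, and translate back. The function $\bar\omega=\delta^{-1/2}\xi+\omega-(t/\delta)B(\xi,\xi)$ has error $O(\delta^{-1/2})$. By~\eqref{stab}, we obtain the common translation by $-B(\xi,\xi)$.

Call $\xi=c\cos(j\cdot x+c')$ a \emph{wave}; then $B(\xi,\xi)=0$. If $\xi_1,\xi_2$ are admissible waves, we take $\xi=\xi_1+s\xi_2$ and conclude that $Q(\xi_1,\xi_2)$ is admissible. Following the lattice paths used after~\eqref{first}, we see that all trigonometric polynomials are admissible. By closedness, $z\rightsquigarrow z+\hat\xi$ for every smooth~$z$ and every $\xi\in H$.

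\smallskip
{\it Step 2: Action on the difference.} Let $\xi$ be a wave. We have $T_\xi=b\cdot\nabla+K$, where $b$ is smooth and divergence-free, and $K$ has order~$-1$. Thus $T_\xi$ generates a group in every Sobolev space, and $\|e^{sT_\xi}\|\le e^{C|s|}$ in~$H$. Translate by $\delta^{-1}\xi$, wait for time~$\delta$, and translate back. The function
$$
\bar\omega=\delta^{-1}\xi+e^{-(t/\delta)T_\xi}\omega+(t/\delta)\,\nu\Delta\xi
$$
has error~$O(1)$. By~\eqref{stab}, in the limit the difference~$\rho$ of the two components is replaced by~$e^{-T_\xi}\rho$.

Fix a smooth pair $z=(\omega,\omega+\rho)$ with $\rho\ne0$. Let $\RR$ be the closure in~$H$ of the set of smooth~$\rho'$ such that $z\rightsquigarrow(0,\rho')$. Let $\mathfrak S$ be the set of bounded operators on~$H$ mapping~$\RR$ into itself. This is a strongly closed semigroup, and it contains $e^{sT_\xi}$ for all waves~$\xi$ and all $s\in\R$. We shall prove that $\RR=H$.

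We use Chernoff's product formula~\cite{Che68} in the following form. Suppose that $\|G(t)\|\le e^{Ct}$, and that $G(t)y=y+tZy+o(t)$ for smooth~$y$, where $Z$ is a bounded operator. Then $G(t/n)^n\to e^{tZ}$ strongly.

\smallskip
{\it Step 3: Rotation of the phases.} Let $X=T_{\cos j\cdot x}$, $Y=T_{\sin j\cdot x}$ and $G_s=e^{sX}e^{sY}e^{-sX}e^{-sY}$. For smooth~$y$,
$$
G_sy=y+s^2[X,Y]y+O(s^3),\qquad [X,Y]=\tfrac i2D_j .
$$
Let us check that $\|G_s\|\le1+Cs^2$. The operators $X+X^*$ and $Y+Y^*$ have order~$-1$. Their quadratic forms therefore have derivatives $O(\|y\|^2)$ along each of the four flows. Up to sign, these forms are the derivatives of~$\|y\|^2$ along the flows. Hence the contributions of order~$s$ to $\|G_sy\|^2-\|y\|^2$ cancel in pairs, and the rest is $O(s^2\|y\|^2)$.

By Chernoff's formula, applied also with $X$ and~$Y$ interchanged, $e^{iD}\in\mathfrak S$ for all $D\in\mathfrak d$. These operators are unitary. By Lemma~\ref{l-diag}, their strong closure contains, for every~$l$, the reflection~$R_l$ that changes the sign of the modes~$\pm l$.

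\smallskip
{\it Step 4: Transitivity.} Let $\mathfrak h$ be the set of real operators with finitely many non-zero entries whose one-parameter groups lie in~$\mathfrak S$. By the finite-dimensional product formulas, $\mathfrak h$ is a Lie algebra. Let $k\nparallel l$, and let $T=T_\xi$ for a wave~$\xi$ of frequency $k-l$. The operator
$$
\tfrac14\bigl(T-R_kTR_k-R_lTR_l+R_kR_lTR_lR_k\bigr)
$$
consists of the entries of~$T$ connecting $\{\pm k\}$ with~$\{\pm l\}$. By Chernoff's formula, it belongs to~$\mathfrak h$. Taking for~$\xi$ the cosine and the sine, we see that the complexification of~$\mathfrak h$ contains~$X_{k,l}$.

By Lemma~\ref{l-sl}, $\mathfrak S$ contains the group $SL(\mathsf P_\lambda H)$, extended by the identity, for every~$\lambda$. For large~$\lambda$ we have $\mathsf P_\lambda\rho\ne0$. Hence $\RR$ contains $\rho'+(I-\mathsf P_\lambda)\rho$ for every non-zero $\rho'\in\mathsf P_\lambda H$, and $\RR=H$. By Step~1, $z\rightsquigarrow z'$ for every $z'\in H\times H$.

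\smallskip
{\it Step 5: Conclusion.} Under the free flow, any $z\in\XX$ becomes smooth at once and stays in~$\XX$ for a short time. Hence $z\rightsquigarrow z'$ for all $z\in\XX$ and all~$z'$. It remains to prescribe the time~$t$. Let $O\subset\XX$ be an open ball. There are a smaller ball~$O'$ and $\tau>0$ such that free trajectories issued from~$O'$ stay in~$O$ for time~$\tau$. Steer the pair into~$O'$ before time~$t$ and let it evolve freely. After each period~$\tau$, if time is left, steer it back to~$O'$ in less than the remaining time. After finitely many repetitions, the pair is in~$O$ at time~$t$. This proves~(H$_4$).

\section{The sign of the Lyapunov exponent}\label{s5}

We prove assertion~(c) of Theorem~\ref{MT}. For a solution~$\omega(t)$ of~\eqref{NS}, let $J_{j,k}$ be the linearised propagator, and let
$$
\Gamma_k=C\exp\Bigl(C\int_k^{k+1}\|\nabla\omega\|^2\dd t\Bigr)
$$
with a large~$C$. Let $w_t$ be the difference between another solution and~$\omega(t)$. We have $|(B(w,\omega),w)|\le C\|\nabla\omega\|\,\|w\|\,\|\nabla w\|$ and $\|B(w,w)\|_{H^{-1}}\le C\|w\|\,\|\nabla w\|$. The energy estimates for~$w$, for the linearised solution, and for their difference give
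\begin{equation}\label{C2}
\|J_{k,k+1}\|\le\Gamma_k,\quad \sup_{k\le t\le k+1}\|w_t\|\le\Gamma_k\|w_k\|,\quad \|w_{k+1}-J_{k,k+1}w_k\|\le\Gamma_k\|w_k\|^2 .
\end{equation}
Consequently, for $k\ge n$,
\begin{equation}\label{duh}
\|w_k-J_{n,k}w_n\|\le\sum_{j=n}^{k-1}\|J_{j+1,k}\|\,\Gamma_j\|w_j\|^2 .
\end{equation}

\begin{lemma}\label{l-temp}
Let $\chi'>\chi$ and $\e>0$. For any initial state, the following properties hold almost surely.
\begin{itemize}
\item[\rm(a)] There are finite numbers $Z_n\ge1$, $n\ge0$, such that
$$
\|J_{j,k}\|\le Z_ne^{\chi'(k-j)+\e|n-k|},\qquad \Gamma_k\le Z_ne^{\e|n-k|}\qquad\text{for }0\le j\le k .
$$
The upper density of $\{n:Z_n>Z\}$ tends to zero as $Z\to\infty$.
\item[\rm(b)] $\limsup_nn^{-1}\sum_{k<n}(\log\Gamma_k-L)^+\to0$ as $L\to\infty$.
\item[\rm(c)] If $\chi>0$, then $n^{-1}\log\|J_{0,n}e\|\to\chi$ for all~$e$ outside a proper closed subspace of~$H$.
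\end{itemize}
\end{lemma}

\begin{proof}
Consider first a stationary solution on the whole time axis. It is ergodic, and $\E\log\Gamma_0<\infty$. Birkhoff's theorem gives~(b), and Ruelle's multiplicative ergodic theorem for compact operators~\cite{Rue82} gives~(c). By Kingman's theorem, $K_k=\sup_{j\le k}e^{-\chi'(k-j)}\|J_{j,k}\|$ is finite. The increments of the stationary sequence $\log K_k$ are bounded above by the integrable variables $\log\Gamma_k+|\chi'|$. Hence $\log K_k=o(|k|)$ as $|k|\to\infty$. The stationary sequence $Z_n=\sup_ke^{-\e|n-k|}\max(K_k,\Gamma_k)$ is therefore finite, and it satisfies~(a).

For an arbitrary initial state, relation~\eqref{ac} transfers these properties to the trajectory on $[1,\infty)$. Adding the first time step multiplies~$Z_n$ by a finite factor independent of~$n$. For~(c), we also use that $J_{0,1}$ has dense range, by backward uniqueness for the adjoint equation~\cite{BT73}.
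\end{proof}

\subsubsection*{Negative exponent}
Let $\chi<\chi'<0$ and $\e=|\chi'|/4$. Suppose that $Z_n\le Z$. Induction in~\eqref{duh} shows that there is $\delta(Z)>0$ such that, if $\|w_n\|\le\delta(Z)$, then
\begin{equation}\label{decay}
\|w_k\|\le2Z\|w_n\|\,e^{(\chi'+\e)(k-n)}\quad\text{for }k\ge n .
\end{equation}
Indeed, under the induction hypothesis, the right-hand side of~\eqref{duh} is at most $CZ^4\|w_n\|^2e^{(\chi'+\e)(k-n)}\sum_{j\ge0}e^{(\chi'+3\e)j}$.

Taking $n=0$, we see that two sufficiently close distinct states approach each other with positive probability. This is incompatible with~(C), since in that case $\mm$ does not charge the diagonal. Hence~(S) holds.

Now take any two initial states. By~(S), the averages $n^{-1}\sum_{k<n}(1\wedge\|w_k\|)$ tend to zero almost surely along a subsequence. By Lemma~\ref{l-temp}(a), there is a random~$Z$ for which $\{n:Z_n\le Z\}$ has lower density at least~$\frac12$. Thus, almost surely, some~$n$ satisfies both $Z_n\le Z$ and $\|w_n\|\le\delta(Z)$. Exponential decay follows from~\eqref{decay} and~\eqref{C2}.

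\subsubsection*{Positive exponent}
Let $\chi>0$, $\chi'=1.1\chi$ and $\e=0.1\chi$. We use hyperbolic times along a segment of initial states, in the spirit of~\cite{ABV00,Bur24}.

\smallskip
{\it Step 1: Good times.} For each initial state, Lemma~\ref{l-temp}(c) shows that almost surely some vector of the real orthonormal trigonometric basis grows at rate~$\chi$. Integrate over a non-degenerate Gaussian product measure on~$H$ and apply Fubini's theorem. We find a basis vector~$e$ and a state~$\omega^0$ such that, along the solution~$\omega^s(t)$ issued from $\omega^0+se$, the vectors $v_k=J_{0,k}e$ grow at rate~$\chi$ for a set of pairs $(s,W)$, $s\in[0,1]$, of positive measure.

Call $n$ \emph{good} for $(s,W)$ if $Z_n\le Z$ and
\begin{equation}\label{pliss}
\|v_k\|\le e^{-0.9\chi(n-k)}\|v_n\|\quad\text{for }0\le k\le n .
\end{equation}
On the above set, the running maximum of $\log\|v_n\|-0.9\chi n$ is asymptotic to~$0.1\chi n$. It increases only at times~$n$ satisfying~\eqref{pliss}, and then by at most $\log\Gamma_{n-1}$. By Lemma~\ref{l-temp}(b), these times have positive lower density. Let $\mathcal G_n$ be the random set of $s\in[0,1]$ for which $n$ is good. By Lemma~\ref{l-temp}(a) and Fatou's lemma, we can fix a deterministic~$Z$ such that
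\begin{equation}\label{good}
\limsup_{n\to\infty}\E\,\Leb(\mathcal G_n)>0 .
\end{equation}

{\it Step 2: Macroscopic separation.} There is $\eta\in(0,1)$, depending only on~$Z$ and~$\chi$, with the following property. If $s\in\mathcal G_n$ and $|\sigma|\le\delta_s:=\eta/\|v_n\|$, then $w_k=\omega^{s+\sigma}(k)-\omega^s(k)$ satisfies
$$
\|w_k-\sigma v_k\|\le\tfrac\eta4\,e^{-0.9\chi(n-k)}\quad\text{for }0\le k\le n .
$$
Indeed, if this holds for all $j<k$, then $\|w_j\|\le2\eta e^{-0.9\chi(n-j)}$ by~\eqref{pliss}. The right-hand side of~\eqref{duh}, taken from time~$0$, is then at most
$$
4\eta^2Z^2e^{-1.6\chi(n-k)}\sum_{j<k}e^{-0.6\chi(k-j)},
$$
which closes the induction for small~$\eta$. In particular, $\|w_n\|\ge\eta/2$ whenever $\frac34\delta_s\le|\sigma|\le\delta_s$. Note also that $\delta_s<1$.

\smallskip
{\it Step 3: Conclusion.} Let $\mathcal N_n=\{s\in[-1,2]:\|\omega^s(n)-\omega^0(n)\|\ge\eta/4\}$. If $s\in\mathcal G_n\setminus\mathcal N_n$, then by Step~2 at least a quarter of the interval $[s-\delta_s,s+\delta_s]$ lies in~$\mathcal N_n$. The Hardy--Littlewood maximal inequality gives $\Leb(\mathcal G_n)\le C\Leb(\mathcal N_n)$. Under~(S), we would have $\E\,\Leb(\mathcal N_n)\to0$, contradicting~\eqref{good}. Hence~(C) holds, and Theorem~\ref{MT} is proved. \qed

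\section{Appendix}

Both lemmas below use only Hypothesis~(H$_1$). We denote by~$\mathsf P$ any of the projections~$\mathsf P_\lambda$.

\subsection{Local theory}

\begin{lemma}\label{l-local}
For any $R>0$ there are $t_R\in(0,1]$ and $C>0$ such that the following properties hold for $t\le t_R$, $r\in[0,r_0]$, $|u|_r\le R$ and $\|g\|_{E_t}\le2$.
\begin{itemize}
\item[\rm(a)] $|S_t(u,g)-e^{-\nu tA}u-g(t)|_r\le Ct^{1-a}$ and $|S_t(u,g)|_{r_0t}\le C$.
\item[\rm(b)] The map $S_t:H\times E_t\to H$ is $C^2$ near $(u,g)$, and its first two derivatives are bounded by~$C$.
\item[\rm(c)] The operator $J_{s,t}-e^{-\nu(t-s)A}$ has norm at most $Ct^{1-a}$ with respect to both $\|\cdot\|$ and~$|\cdot|_r$.
\end{itemize}
The same holds, with the same constants, for the equation projected by~$\mathsf P$.
\end{lemma}

\begin{proof}
The function $y(t)=S_t(u,g)-g(t)$ is the solution of
$$
y(t)=e^{-\nu tA}u+\int_0^te^{-\nu(t-s)A}\bigl(N(y+g)-\nu Ag\bigr)\,\dd s .
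$$
For $0<t\le1$, we have $\|A^a\exp(r_0tA^{1/2}-\nu tA)\|\le Ct^{-a}$. By~(H$_1$), the integral term is a polynomial in $(y,g)$ whose multilinear parts have norms $O(t^{1-a})$. This is true both for the norm $\sup_s|y(s)|_r$ and for the Foias--Temam norm $\sup_s|y(s)|_{r_0s}$; cf.~\cite{FT89}. The contraction principle in these two norms gives~(a). The implicit function theorem with $r=0$ gives~(b). The same estimate for the linearised integral equation gives~(c). Finally, $\mathsf P$ commutes with~$A$ and increases none of the norms.
\end{proof}

\subsection{Galerkin approximation of brackets}

\begin{lemma}\label{l-trees}
For any $r\in(0,r_0]$ and $R>0$ there is $C>0$ with the following property. Let $\mathsf P=\mathsf P_{\lambda^2}$, $x\in\mathsf PH$ and $|u|_r+|x|_r\le R$. Then every $X\in\Br_n$ is defined at~$u$, and
$$
\|X(u)-X^{\mathsf P}(x)\|\le(Cn)^{Cn}\bigl(|u-x|_{r/2}+e^{-r\lambda/2}\bigr).
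$$
\end{lemma}

\begin{proof}
We may assume that $q\ge1$. Let $F_0,\dots,F_q$ be the multilinear parts of~$F$. Since $\|A\exp(-\sigma A^{1/2})\|\le C\sigma^{-2}$, Hypothesis~(H$_1$) gives
\begin{equation}\label{vertex}
|F_j(u_1,\dots,u_j)|_{s-\sigma}\le C\sigma^{-2}|u_1|_s\cdots|u_j|_s,\qquad 0<\sigma\le s\le r .
\end{equation}
The vector $X(u)$ is a signed sum of trees. Each tree is a composition of at most~$n$ vertices, labelled by the~$F_j$ or the~$\varphi_i$, and has at most~$qn$ leaves equal to~$u$. A bracket substitutes one tree for a leaf of another, so there are at most $(q+1)^n(qn)^n$ trees. Using~\eqref{vertex} with $\sigma=r/(2n)$ at each vertex, we bound every tree by $(Cn)^{Cn}$ in the norm~$|\cdot|_{r/2}$.

The vector $X^{\mathsf P}(x)$ is given by the same trees, with leaves~$x$ and with~$\mathsf P$ inserted after every vertex. Make these $O(n)$ changes one at a time. Each resulting difference contains either one leaf $u-x$, measured in $|\cdot|_{r/2}$, or one factor $I-\mathsf P$. In the second case we use $|(I-\mathsf P)y|_{s-r/2}\le e^{-r\lambda/2}|y|_s$. In both cases, the remaining radius~$r/2$ suffices for the vertices.
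\end{proof}

\end{document}
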